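\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=2.7cm, bottom=2.7cm, left=2.7cm, right=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}

\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbk}{\Bbbk}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Ca}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Cf}{\mathcal{F}}
\newcommand{\Cp}{\mathcal{P}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\sH}{\mathsf{H}}
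\newcommand{\sR}{\mathsf{R}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Graded characters for restricted rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the graded characters of all simple modules, and the composition numbers of all baby Verma modules, for the restricted rational Cherednik algebras of $G(r,1,n)$ and of $G(r,p,n)$, $n\geq 3$, at every parameter. This solves Gordon's problem for these groups, in particular for the classical Weyl groups. The answer is a recursion of Kazhdan--Lusztig type for the Dirac index polynomials, whose input is a generating function of reverse plane partitions. The proof compares two gradings on a block. The first is positive, exists for every complex reflection group, and comes from a pair of Dirac operators with the same square. The second is combinatorial and is not positive in general. We show that they agree once a polynomial ring of central elements has been split off.
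\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Etingof and Ginzburg \cite{EG} attached a family of rational Cherednik algebras $\sH_{t,c}$ to every complex reflection group $G\subseteq GL(\fh)$. At $t=0$ the algebra is finite over its centre, and Gordon \cite{Go} introduced a finite-dimensional quotient $\bar\sH_{0,c}$, the restricted rational Cherednik algebra. Each irreducible $G$-module $\lambda$ gives a baby Verma module $\bar M(\lambda)$ with a simple top $L(\lambda)$, and every simple $\bar\sH_{0,c}$-module arises in this way. Gordon asked for the graded $G$-character of $L(\lambda)$ or, equivalently, for the graded multiplicity $n_{\lambda,\mu}(\bq)$ of $L(\mu)$ in $\bar M(\lambda)$. This is the main problem about these algebras \cite[Problems 2.15 and 2.16]{Th2}. Ciubotaru and De Martino \cite{CDM} showed that the numerator of the character is the Dirac index of $L(\lambda)$. The problem is thus to compute its coefficients $d_{\lambda,\mu}(\bq)$, the Dirac index polynomials.

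The answer is known at smooth points of the Calogero--Moser space \cite{Go,Be1}, for cyclic and dihedral groups and, by computer, for a number of small exceptional groups \cite{Th1,Th2}. For the infinite family $G(r,p,n)$ one knows the blocks \cite{GoM,Be2,Ma} and some simple modules on which $\fh$ and $\fh^*$ act by zero \cite{BT}. The ungraded decomposition matrix of any block has rank one \cite{BR}. To our knowledge, no formula was available for the blocks at singular points, even in type $B_n$. The corresponding problem for $G(r,1,n)$ at $t\neq0$ was solved in \cite{RSVV,Lo,We1}. In this paper we solve it at $t=0$.

\subsection{}\label{ss:statement}
Let $G=G(r,1,n)$. Its irreducible modules are labelled by the $r$-partitions $\lambda=(\lambda^0,\dots,\lambda^{r-1})$ of $n$, and the parameter $c$ amounts to complex numbers $\kappa,h_0,\dots,h_{r-1}$, see \eqref{e:relations}. The case $\kappa=0$ is elementary (Remark \ref{r:kappa}). Otherwise we rescale so that $\kappa=1$.

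For the box $b$ in row $i$ and column $j$ of $\lambda^\beta$, put $\beta(b)=\beta$ and call $a(b)=h_\beta+j-i$ the \emph{colour} of $b$. Fix a multiset of $n$ colours, and let $\Cf$ be the set of $r$-partitions having these colours. A \emph{filling} of $\lambda\in\Cf$ is a real function $Y$ on its boxes which increases strictly along rows and columns and satisfies $Y(b)>\beta(b)$. The \emph{initial filling} is $Y_\lambda(b)=\beta(b)+k/(n+1)$, where $b$ is the $k$-th box of its component, read row by row. A filling $Y$ of $\lambda$ has \emph{type} $\mu\in\Cf$ if there is a colour-preserving bijection $b\mapsto b'$ onto the boxes of $\mu$ such that $Y(b)\equiv Y_\mu(b')$ modulo $r$. In the space of real functions on the boxes, we call the following hyperplanes \emph{essential walls} and give each a degree:
\begin{equation}\label{e:walls}
\begin{array}{llll}
\text{(i)}& Y(b)-Y(b')\in r\bbz, & b\neq b',\ a(b)=a(b'), &\text{of degree }-2;\\
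\text{(ii)}& Y(b)-Y(b')\in r\bbz, & a(b)=a(b')+1, &\text{of degree }1;\\
\text{(iii)}& Y(b)\in j+r\bbz, & a(b)=h_j, &\text{of degree }1.
\end{array}
\end{equation}
Let $\deg Y$ be the sum of the degrees of the essential walls that separate $Y$ from $Y_\lambda$, and let $|Y|=\sum_b(\lfloor Y(b)\rfloor-\beta(b))$. Define a matrix indexed by $\Cf$ by
\[
K_{\lambda,\mu}(\bq,\bv)=\sum_Y\bq^{|Y|}\bv^{\deg Y},
\]
the sum being over the fillings of $\lambda$ of type $\mu$. For an interval of colours $I=\{a,a+1,\dots,a'\}$, let $m_I$ be the number of removable boxes of $\lambda$ with colour in $I$, minus the number of addable ones. It depends only on $\Cf$, see \eqref{e:mI}. Put
\[
S(\bq,\bv)=\prod_I\ \prod_{0\leq i<m_I}\big(1-\bq^{r|I|}\bv^{2-m_I+2i}\big)^{-1}.
\]
We have $K\equiv\textup{Id}$ modulo $\bq$. Hence there is a unique factorisation
\begin{equation}\label{e:factor}
K=S\cdot P\cdot Q,\qquad P\in\textup{Id}+\bq\bv\,\textup{Mat}_\Cf\big(\bbz[\bv][[\bq]]\big),\qquad Q(\bq,\bv)=Q(\bq,\bv^{-1}).
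\end{equation}
It is computed one power of $\bq$ at a time, by writing a Laurent polynomial in $\bv$ as the sum of an element of $\bv\bbz[\bv]$ and a symmetric one.

\begin{thmintro}\label{t:A}
Let $G=G(r,1,n)$, $\kappa=1$ and $\lambda\in\Cf$. All composition factors of $\bar M(\lambda)$ are labelled by $\Cf$, and
\[
n_{\lambda,\mu}(\bq)=\prod_{i=1}^n(1-\bq^{ri})\cdot S(\bq,1)\,P_{\lambda,\mu}(\bq,1).
\]
The matrix of Dirac index polynomials is $[d_{\lambda,\mu}(\bq)]=S(\bq,1)^{-1}P(\bq,1)^{-1}$, so that
\[
\ch(L(\lambda),g,\bq)=\frac{\sum_{\mu\in\Cf}d_{\lambda,\mu}(\bq)\Tr(g,\mu)}{\det_{\fh^*}(1-g\bq)},\qquad g\in G.
\]
\end{thmintro}

The polynomial $n_{\lambda,\mu}$ has degree at most $\sum_i(ri-1)$, so only that many steps of the recursion are needed. The variable $\bv$ also has a meaning: it gives the radical layers of the standard modules (Corollary \ref{c:layers}).

Now let $G'=G(r,p,n)\subseteq G$. Assume that its parameter is invariant under conjugation by $G$, which is automatic for $n\geq3$, and extend it to $G$ by zero. Then $h_j$ has period $r/p$. The cyclic shifts $\theta$ of the components by multiples of $r/p$ form a group of order $p$. The stabiliser of $\lambda$ in this group acts on $\lambda$ and on $L(\lambda)$, and its eigenspaces in the $L(\lambda)$ are the simple modules for $G'$ (see section \ref{ss:grpn}). Their characters are therefore averages of twisted traces. If $\theta$ has order $e$ and fixes $\mu$, let $\mu^\flat$ consist of the first $r/e$ components of $\mu$. Write $P^\flat$ for the matrix $P$ attached to $(r/e,n/e)$ and $h_0,\dots,h_{r/e-1}$.

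\begin{thmintro}\label{t:B}
Let $\kappa=1$, and let $\theta$ be a shift of order $e$ fixing $\lambda\in\Cf$. Then
\[
\ch(L(\lambda),g\theta,\bq)=\frac{\sum_{\mu}d^\theta_{\lambda,\mu}(\bq)\Tr(g\theta,\mu)}{\det_{\fh^*}(1-g\bq)},\qquad
[d^\theta_{\lambda,\mu}(\bq)]=S(\bq,1)^{-1}\big[P^\flat_{\lambda^\flat,\mu^\flat}(\bq^e,1)\big]^{-1},
\]
for all $g\in G$, where the indices run over the $\theta$-fixed elements of $\Cf$.
\end{thmintro}

These theorems leave out the $34$ exceptional groups, and the groups $G(r,p,2)$ with $p$ even at parameters that are not $G(r,1,2)$-invariant. We do not solve the problem in those cases.

\subsection{}
The positivity behind \eqref{e:factor} comes from a result that holds for all $G$.

\begin{thmintro}[see Theorem \ref{t:grading}]\label{t:C}
Let $G$ be any complex reflection group. The basic algebra of a completed block of $\sH_{0,c}$, deformed over $t$ and $c$, is the completion of a positively graded algebra with quadratic relations, in which the deformation parameters have degree two.
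\end{thmintro}

We prove this by giving a semisimple module its Kempf--Ness inner product. The Koszul complex, used in \cite{CDM} for the Euler--Poincar\'e pairing, then carries two Dirac operators with the same square. The argument is a finite-dimensional version of Verbitsky's theory of hyperholomorphic bundles \cite{Ve}, in the spirit of \cite{Kr}, and it ends with the formality arguments of \cite{DGMS,GM}. For the centre alone, the existence of a positive grading is an instance of Kaledin's conjecture, on which see \cite{NO,XZG}.

The grading of Theorem \ref{t:C} is not explicit. For $G(r,1,n)$ there is a second grading, obtained by the method of Brundan--Kleshchev \cite{BK} and Webster \cite{We2}, in which $K$ is a matrix of graded dimensions and the simple modules are self-dual. If it were positive, a recursion like that of \cite{LLT} would follow. It is not, and without the factor $S$ the recursion gives the wrong answer already for $B_2$ (section \ref{ss:example2}). Our main task is to isolate the failure. In section \ref{s:central} we construct central elements, modelled on the monopole operators of \cite{BFN}, and compute their Poisson brackets. Some of them generate a polynomial tensor factor of the block, which accounts for $S$; a splitting of this kind for slices in the affine Grassmannian appears in \cite{KP}. In section \ref{s:composition} we prove that the two gradings agree on the other factor, because their difference preserves an anisotropic quadratic form.

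\section{The rational Cherednik algebra}\label{s:RCA}

In this section and the next, $G\subseteq GL(\fh)$ is any complex reflection group.

\subsection{Definitions}
Let $V=\fh\oplus\fh^*$, with the symplectic form $\omega$ such that $\omega(y,x)=x(y)$ for $y\in\fh$, $x\in\fh^*$. For a reflection $s$, let $\omega_s$ be the $2$-form with kernel $V^s$ which agrees with $\omega$ on the plane $V_s=(1-s)V$. For $t\in\bbc$ and a conjugation invariant function $c$ on the reflections, $\sH_{t,c}$ is the quotient of $\mathbb T(V)\rtimes G$ by the relations
\[
[v,w]=\varpi_{t,c}(v,w),\qquad\text{where }\ \varpi_{t,c}=t\omega-2\sum_sc(s)\,\omega_s\,s.
\]
The \emph{Euler degree} is $1$ on $\fh^*$, $-1$ on $\fh$ and $0$ on $G$. It is recorded by $\bq$, and the word ``graded'', used without qualification, refers to it.

Fix $c$. Let $R=\bbc[t,\eps]$, where $\eps$ is a finite list of variables. Let $\sH_R$ be the Cherednik algebra over $R$ with parameters $t$ and $c+c'$, where $c'$ is an invariant function whose values are linear forms in $t,\eps$. It is free over $R$, and $\sH_R/(t,\eps)=\sH_{0,c}$.

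\subsection{The centre}\label{ss:centre}
We use the following facts from \cite{EG,Go}; see also \cite{BR}. The centre $Z$ of $\sH_R/(t)$ is a normal domain, finite over $\bbc[\eps]\otimes\bbc[\fh]^G\otimes\bbc[\fh^*]^G$, and $Z/(\eps)$ is the centre of $\sH_{0,c}$. The algebra $\sH_R/(t)$ is prime, is a maximal Cohen--Macaulay $Z$-module, and is Azumaya outside a subset of codimension at least two. The formula $\{z,z'\}=t^{-1}[\tilde z,\tilde z']\bmod t$, with $\tilde z,\tilde z'$ any lifts, defines a Poisson bracket on $Z$.

\subsection{Standard modules}
Let $M(\lambda)=\bbc[\fh]\otimes\lambda$ be the standard $\sH_{0,c}$-module, in which $\fh$ kills $\lambda$. Then $\bar M(\lambda)=M(\lambda)/\bbc[\fh]^G_+M(\lambda)$, and $L(\lambda)$ is the unique graded simple quotient of either. Write $[M(\lambda):L(\mu)]\in\bbz[[\bq]]$ for the graded multiplicity. If $d_i$ are the degrees of $G$, then by \cite[section 3]{CDM}
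\begin{equation}\label{e:index}
\begin{gathered}
n_{\lambda,\mu}(\bq)=\prod_i(1-\bq^{d_i})\,[M(\lambda):L(\mu)],\qquad [d_{\lambda,\mu}(\bq)]=\big[[M(\lambda):L(\mu)]\big]^{-1},\\
\ch(L(\lambda),g,\bq)=\sum_\mu d_{\lambda,\mu}(\bq)\Tr(g,\mu)/\det\nolimits_{\fh^*}(1-g\bq).
\end{gathered}
\end{equation}

\subsection{Completed blocks}\label{ss:blocks}
Let $\fp\supseteq(\eps)$ be a maximal ideal of $Z$, and $\widehat Z$ the completion of $Z$ at $\fp$. Let $L_1,L_2,\dots$ be the finitely many simple modules killed by $\fp$, and $\fj\subseteq\sH_R$ the annihilator of $L=\bigoplus L_i$. Put $\sH_\fp=\varprojlim\sH_R/\fj^k$. Choose orthogonal idempotents $e_i\in\sH_\fp$ lifting rank one idempotents of $\End L_i$, and define the \emph{basic algebra}
\[
\Lambda=\mathsf e\sH_\fp\mathsf e,\qquad \mathsf e=\sum_i e_i.
\]
Thus $\Lambda=\bbk\oplus\rad\Lambda$, where $\bbk=\bigoplus\bbc e_i$.

\begin{lemma}\label{l:block}
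The element $t$ is not a zero divisor in $\Lambda$. The centre of $\Lambda/(t)$ is the normal domain $\widehat Z$, and every $\widehat Z$-linear derivation of $\Lambda/(t)$ is inner.
\end{lemma}

\begin{proof}
The $\fj$-adic topology is also defined by the ideal generated by $t$ and lifts of generators of $\fp$. These form a centralising sequence, so this ideal has the Artin--Rees property \cite[4.2.7]{MR}. Hence $t$ remains a nonzero divisor in $\sH_\fp$, and $\sH_\fp/(t)=\sH_R/(t)\otimes_Z\widehat Z$. By Morita equivalence, $\Lambda/(t)$ has centre $\widehat Z$, is reflexive over it, and is Azumaya in codimension one. Over the Azumaya locus a derivation is the commutator with a unique section of trace zero, and this section extends by reflexivity.
\end{proof}

\section{Dirac operators and the radical grading}\label{s:dirac}

\subsection{The Koszul complex}
Keep the notation of section \ref{ss:blocks}, and regard $e_i$ also as the projection of $L$ onto $L_i$. The wedge product makes
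\[
C=\Hom_G\big({\textstyle\bigwedge}^{\!\bullet}V,\End L\big)
\]
into an algebra containing $\bbk$. We normalise it by $(XX')(v,w)=X(v)X'(w)-X(w)X'(v)$ for $X,X'\in C^1$. From now on $X\in C^1$ denotes the action of $V$ on $L$, so that $X^2=\varpi_{0,c}$.

\begin{lemma}\label{l:central}
For all parameters $t',c'$, the form $\varpi_{t',c'}\in C^2$ is central in $C$.
\end{lemma}

\begin{proof}
For $\phi\in C$ we have $s\phi=(s^*\phi)s$. The form $s^*\phi-\phi$ lies in the ideal generated by $V_s^*$, and $\omega_s$ spans $\bigwedge^2V_s^*$. So $\omega_s\wedge(s^*\phi-\phi)=0$.
\end{proof}

It follows that the graded commutator $D=[X,-]$ is a differential on $C$.

\subsection{A second differential}
Give $\fh$ an invariant inner product, and let $y_i$, $x_i$ be dual orthonormal bases of $\fh$, $\fh^*$. Let $J$ be the antilinear map of $V$ with $Jy_i=x_i$ and $Jx_i=-y_i$. It commutes with $G$, and $\omega_s(Jv,Jw)=\overline{\omega_s(v,w)}$. If $\{v_a\}$ is an orthonormal basis of $V$, then so is $\{Jv_a\}$, and the tensor $\sum v_a\otimes Jv_a$ is antisymmetric. Write $X_a=X(v_a)$.

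Since $L_i$ is simple, its orbit under $GL(L_i)^G$ in $\Hom_G(V,\End L_i)$ is closed \cite{Ki}. A point of least norm on the orbit gives a $G$-invariant inner product on $L_i$ such that
\begin{equation}\label{e:balanced}
\sum_a[X_a^*,X_a]=0.
\end{equation}
Give $L$ the orthogonal sum of these inner products. Define $X'\in C^1$ by $X'(v)=X(Jv)^*$, and put $D'=[X',-]$.

\begin{proposition}\label{p:anticommute}
We have $XX'+X'X=0$. Moreover, $D'^2=0$ and $DD'+D'D=0$.
\end{proposition}

\begin{proof}
Taking adjoints in the defining relations gives $X'^2=-\varpi_{0,\bar c}$, where $\bar c(s)=\overline{c(s^{-1})}$. So $X'^2$ is central and $D'^2=0$. Put $\Omega=XX'+X'X$. The scalar $4$-form $\Tr(\phi^4)$ vanishes for every $\phi\in C^1$. The coefficient of $z^2$ in this identity for $\phi=X+zX'$ is
\[
\Tr(\Omega^2)+2\Tr(X^2X'^2)=0.
\]
Now $\Tr(X^2X'^2)=-\Tr(XX'^2X)=-\Tr(X^2X'^2)$, because $X'^2$ is central. Hence $\Tr(\Omega^2)=0$. Evaluate this form on $(v_a,Jv_a,v_b,Jv_b)$ and sum over $a,b$. By the antisymmetry of $\sum v_b\otimes Jv_b$, we get
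\[
2\Tr\Big(\sum_a\Omega(v_a,Jv_a)\Big)^2=4\sum_{a,b}\Tr\big(\Omega(v_a,v_b)\,\Omega(Jv_a,Jv_b)\big).
\]
From $\Omega(v,w)=[X(v),X(Jw)^*]+[X(Jv)^*,X(w)]$ we see that
\[
\sum_a\Omega(v_a,Jv_a)=2\sum_a[X_a^*,X_a]=0\qquad\text{and}\qquad\Omega(Jv,Jw)=\Omega(v,w)^*.
\]
Thus $\sum_{a,b}\|\Omega(v_a,v_b)\|^2=0$, and $\Omega=0$.
\end{proof}

\subsection{The squares of the Dirac operators}
The inner products on $V$ and $L$ give one on $C$. Consider the Dirac operators $D+D^*$ and $D'+D'^*$.

\begin{proposition}\label{p:formal}
We have $(D+D^*)^2=(D'+D'^*)^2$ and $DD'^*+D'^*D=0$. The maps
\[
(C,D)\longleftarrow(\ker D',D)\longrightarrow(E,0),\qquad E=\ker D'/\im D',
\]
are quasi-isomorphisms of differential graded algebras. The algebra $\ker D'$ contains $\bbk$ and all $\varpi_{t',c'}$.
\end{proposition}

\begin{proof}
Let $\iota(v)$ denote contraction, and put $\iota=\frac12\sum_a\iota(Jv_a)\iota(v_a)$. For $\phi\in C^1$, the commutator of $\iota$ with $[\phi,-]$ is $\sum_a\iota(Jv_a)\ad\phi(v_a)$. Hence
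\[
[\iota,D']=D^*,\qquad[\iota,D]=-D'^*.
\]
Together with $D^2=0$, this gives $DD'^*+D'^*D=0$. It also gives
\[
(D+D^*)^2-(D'+D'^*)^2=[\iota,DD'+D'D]=0.
\]
Both differentials vanish on the kernel of the common square. On each of its other eigenspaces, $D,D',D^*,D'^*$ generate the Clifford algebra of a nondegenerate form in four variables. Such an eigenspace is a sum of spin modules, with bases $\phi,D\phi,D'\phi,DD'\phi$. The assertion about the two maps is clear on these summands. The last assertion follows from Lemma \ref{l:central} and the orthogonality of the $L_i$.
\end{proof}

\subsection{The radical grading}

\begin{theorem}\label{t:grading}
The algebra $\Lambda$ is the completion of an algebra $\bigoplus_{k\geq0}\Lambda_k$, graded by $k$, in which $\Lambda_0=\bbk$ and $t,\eps\in\Lambda_2$. This algebra is generated over $R$ by $\bbk$ and the finite-dimensional space $\Lambda_1$, with relations of degree two.
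\end{theorem}

\begin{proof}
Consider finite-dimensional $R$-algebras $B=\bbk\oplus\rad B$ with $t,\eps\in\rad B$. Put
\[
C_B=\bigoplus_{i,j}e_iCe_j\otimes e_i(\rad B)e_j,
\]
and let $\varpi_B\in C^2_B$ be the central element given by $\varpi_{t,c'}$, which is linear in $t,\eps$. Let $\textup{Def}_C(B)$ be the set of solutions $\phi\in C^1_B$ of
\begin{equation}\label{e:MC}
D\phi+\phi^2=\varpi_B,
\end{equation}
modulo the gauge action of $1+C^0_B$. Equation \eqref{e:MC} says that $X+\phi$ makes $\bigoplus L_i\otimes e_iB$ into an $(\sH_R,B)$-bimodule lifting $L$. Every such lift has this form up to isomorphism, as representations of $G$ are rigid. By Morita equivalence, $\textup{Def}_C(B)$ is therefore the set of continuous $R$-algebra maps $\Lambda\to B$ that fix $\bbk$, modulo conjugation by $1+\bigoplus e_i(\rad B)e_i$.

Define $\textup{Def}$ in the same way for $\ker D'$ and $E$. The maps of Proposition \ref{p:formal} induce bijections between these sets, by the proof of \cite[Theorem 2.4]{GM}. That proof is not affected by the presence of $\varpi_B$ or by the noncommutativity of $B$. Indeed, let $N\subseteq\rad B$ be an ideal killed by $\rad B$ on both sides, and let $\phi$ lift a solution over $B/N$. As $\varpi_B$ is closed and central, $D\phi+\phi^2-\varpi_B$ is a cocycle with coefficients in $N$. Its class in $H^2$ is the obstruction to lifting the solution. The lifts, modulo gauge transformations trivial over $B/N$, form a torsor under $H^1$, and their stabilisers are $H^0$. Induction on $\dim B$ gives an equivalence of the groupoids of solutions.

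Let $W$ be the $\bbk$-bimodule with $e_iWe_j=(e_iE^1e_j)^*$. An element $\phi\in E^1_B$ is a bimodule map $W\to\rad B$. For $E$, equation \eqref{e:MC} reads $\phi^2=\varpi_B$, and each of its components equates a quadratic expression in $W$ with a linear one in $t,\eps$. Let $\Lambda^{\textup{gr}}$ be the quotient of $R\otimes\mathbb T_\bbk(W)$ by these relations. Since $E^0=\bbk$, the set $\textup{Def}_E(B)$ consists of the maps $\Lambda^{\textup{gr}}\to B$ modulo the same conjugation as above. Apply this to the finite-dimensional quotients of $\Lambda$ and $\Lambda^{\textup{gr}}$. We obtain maps in both directions between $\Lambda$ and the completion of $\Lambda^{\textup{gr}}$. Their composites are inner automorphisms modulo every power of the radical, so the maps are isomorphisms.
\end{proof}

We call a grading as in Theorem \ref{t:grading} a \emph{radical grading}. The filtration that it defines is intrinsic:
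\begin{equation}\label{e:filtration}
\prod_{j\geq k}\Lambda_j=\sum_{a+2b\geq k}(\rad\Lambda)^a(t,\eps)^b.
\end{equation}

\section{The combinatorial grading}\label{s:KLR}

From now on $G=G(r,1,n)$ with $r\geq2$, and $\fh=\bbc^n$. (For $r=1$ the same arguments apply.)

\subsection{Formulae}
Let $\zeta=e^{2\pi\sqrt{-1}/r}$. Let $g_i\in G$ be the diagonal reflection that multiplies $x_i$ by $\zeta$, let $s_{ij}$ be the transpositions, and put $s_i=s_{i,i+1}$. Write $g_i=\zeta^{\rho_i}$, so that any function of the \emph{residues} $\rho_i\in\bbz/r$ is an element of $\bbc G$. With $\delta$ denoting an indicator function, the relations of $\sH_{t,c}$ are
\begin{equation}\label{e:relations}
\begin{aligned}
[y_i,x_i]&=t+h_{\rho_i}-h_{\rho_i+1}+\kappa\sum_{j\neq i}s_{ij}\,\delta(\rho_i=\rho_j),\\
[y_i,x_j]&=-\kappa\, s_{ij}\,\delta(\rho_i=\rho_j+1)\qquad(i\neq j).
\end{aligned}
\end{equation}
Here $\kappa=-rc(s_1)$ and $h_{j+1}-h_j=2\sum_{l=1}^{r-1}c(g_1^l)\zeta^{jl}$. Multiplying $c$ by a nonzero scalar does not change $\sH_{0,c}$, and we assume that $\kappa=1$. We take $R=\bbc[t,\eps_0,\dots,\eps_{r-1}]$, and obtain $\sH_R$ by replacing $h_j$ with $\tilde h_j=h_j+jt+\eps_j$ for $0\leq j<r$.

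The Dunkl--Opdam elements and the raising and lowering operators are
\[
u_i=x_iy_i+\tilde h_{\rho_i}+\sum_{j<i}s_{ij}\,\delta(\rho_i=\rho_j),\qquad\Phi=x_1s_1\cdots s_{n-1},\qquad\Psi=y_ns_{n-1}\cdots s_1.
\]
The algebra $\Cp=R[u_1,\dots,u_n,g_1,\dots,g_n]$ is commutative. The extended affine symmetric group $\widehat S_n=\langle\sigma_1,\dots,\sigma_{n-1},\pi\rangle$ acts on it: $\sigma_i$ exchanges the indices $i$ and $i+1$, while $\pi$ sends $(u_i,\rho_i)$ to $(u_{i+1},\rho_{i+1})$ for $i<n$, and $(u_n+t,\rho_n+1)$ to $(u_1,\rho_1)$. We use the following polynomial representation, written in our normalisation.

\begin{proposition}[\cite{DO,Gr}, {\cite[section 2]{We2}}]\label{p:polynomial}
The algebra $\sH_R$ is generated by $\Cp$, the $s_i$, $\Phi$ and $\Psi$, and it is free over $\Cp$. It embeds in $\Frac(\Cp)\rtimes\widehat S_n$ by
\[
s_i\mapsto\sigma_i+\frac{\delta(\rho_i=\rho_{i+1})}{u_{i+1}-u_i}(1-\sigma_i),\qquad\Phi\mapsto\pi,\qquad\Psi\mapsto\pi^{-1}(u_1-\tilde h_{\rho_1}).
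\]
The same is true modulo $(t)$ and modulo $(t,\eps)$.
\end{proposition}

In particular, symmetric polynomials in the $u_i$ are central modulo $t$. We label the irreducible $G$-modules so that $\rho_i$ acts on the Young basis vector of a standard tableau by $\beta(b)$, where $b$ is the box containing $i$. On this vector of $M(\lambda)$, the element $u_i$ acts by $a(b)$. So the central character of $L(\lambda)$ determines the multiset of colours of $\lambda$. We fix this multiset, and with it the set $\Cf$.

\subsection{Walls}
A \emph{weight} is a sequence $\nu=(a_i,\rho_i)_{i=1}^n$, where $(a_i)$ is an ordering of the colours and $0\leq\rho_i<r$. Weights are points of $\Spec\Cp/(t,\eps)$, and the completion of $\Cp$ at them is
\[
\widehat\Cp=\bigoplus_\nu\bbc[[t,\eps,\xi_1,\dots,\xi_n]]\,1_\nu,\qquad\xi_i1_\nu=(u_i-a_i-\rho_it)1_\nu.
\]
Put $\widehat\Ca=\widehat\Cp\otimes_\Cp\sH_R$. It is a subalgebra of $\Frac(\widehat\Cp)\rtimes\widehat S_n$.

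Take $n$ \emph{strands} $b$ with colours $a(b)$, for instance the boxes of some $\lambda\in\Cf$, and give them real positions $Y(b)$. The \emph{walls} are the hyperplanes $Y(b)\in\bbz$ and $Y(b)-Y(b')\in\bbz$. They cut out \emph{alcoves}. An alcove has a weight, namely the list of pairs $(a(b),\lfloor Y(b)\rfloor\bmod r)$ in order of increasing fractional part, and $\xi_i$ is called the \emph{dot} of the $i$-th strand in this list. The group $\widehat S_n$ acts simply transitively on the alcoves: $\sigma_i$ exchanges the $i$-th and $(i+1)$-th fractional parts, and $\pi$ raises the last strand past an integer.

Use $\widehat S_n$ to identify the polynomial rings of all alcoves. The dot of $b$ then becomes $\xi_b+rt\lfloor Y(b)/r\rfloor$ for a variable $\xi_b$. We attach a linear form $\ell_H$ to each essential wall $H$ of \eqref{e:walls}. It is $\pm(\xi_b-\xi_{b'}+rmt)$ for the wall $Y(b)-Y(b')=rm$, and $\xi_b-\eps_j+rmt$ for the wall $Y(b)=j+rm$.

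To each crossing of a wall, starting from an alcove of weight $\nu$, attach an operator $\psi=\psi1_\nu$:
\begin{itemize}
\item for a wall of type (i), $\psi=(\xi_{i+1}-\xi_i)^{-1}(1-\sigma_i)$;
\item for a wall of type (ii), $\psi=\sigma_i(\xi_i-\xi_{i+1})$ if $a_i=a_{i+1}+1$, and $\psi=\sigma_i$ in the other direction;
\item for a wall of type (iii), $\psi=\pi$ upwards and $\psi=\pi^{-1}(\xi_1-\eps_j)$ downwards;
\item for an inessential wall, $\psi$ is $\sigma_i$ or $\pi^{\pm1}$.
\end{itemize}
We fix the signs so that crossing and recrossing a wall $H$ of type (ii) or (iii) gives $\ell_H$. Let $\Ca$ be the $R$-algebra generated by the $1_\nu$, the dots and the operators $\psi$.

\begin{lemma}\label{l:KLR}
We have $\widehat\Ca=\widehat\Cp\Ca$. Hence $\sH_R$ and $\Ca$ have the same finite-dimensional modules on which the action of the polynomials extends continuously to $\widehat\Cp$.
\end{lemma}

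\begin{proof}
Compare the generators, using Proposition \ref{p:polynomial}. If $\rho_i\neq\rho_{i+1}$, then $s_i1_\nu=\sigma_i1_\nu$. If $\rho_i=\rho_{i+1}$, then
\[
(s_i-1)1_\nu=\frac{u_{i+1}-u_i-1}{u_{i+1}-u_i}(\sigma_i-1)1_\nu.
\]
In each case $s_i1_\nu$ is a unit of $\widehat\Cp$ times $\psi$, plus an element of $\widehat\Cp$. Likewise $\Phi1_\nu$ and $\Psi1_\nu$ are unit multiples of the corresponding $\psi$. So both algebras become $\widehat\Ca$ on completing their polynomial subalgebras.
\end{proof}

\subsection{Gradings and duality}
The algebra $\Ca$ has two gradings. In the \emph{colour degree}, raising or lowering a strand of colour $a$ past an integer has degree $\pm[a]$ in the free abelian group on the colours, and the other generators have degree zero. The Euler degree is the total colour degree.

In the \emph{$\bv$-degree}, the dots and $t,\eps$ have degree $2$, and $\psi$ has the degree of its wall, which is zero for an inessential wall. To see that this is a grading, assign to the group element from one alcove to another a signed count of the walls of types (ii) and (iii) between them. The sign is $-1$ in the direction in which $\psi$ has a linear factor, and $+1$ in the other. This count is additive, and it makes each $\psi$ homogeneous of the stated degree.

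There is an anti-involution $\star$ of $\Ca$ which fixes the polynomials and exchanges the two operators $\psi$ of each wall. It sends the group element from one alcove to another to its inverse, multiplied by $\ell_H^{\pm1}$ for each wall of type (ii) or (iii) between them, with the signs just used, and by $-1$ for each wall of type (i). It preserves the $\bv$-degree and negates the colour degree.

\subsection{Standard modules}
Let $\widehat R=\bbc[[t,\eps]]$, and let $\widehat M(\lambda)=\widehat R\otimes\bbc[\fh]\otimes\lambda$ be the deformed standard module. It is an $\widehat\Ca$-module. The fillings of $\lambda$ form a convex set $\Cc_\lambda$, bounded by walls of types (ii) and (iii). Choose an \emph{initial alcove} whose closure contains $Y_\lambda$, and call its weight $\nu_\lambda$. The order of its fractional parts is a standard tableau, with Young basis vector $f_\lambda\in\lambda$. The alcoves of $\Cc_\lambda$ of weight $\nu_\mu$ correspond to the fillings of type $\mu$.

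Define the \emph{intertwiner} of a crossing to be $\sigma_i$ for a wall of type (i), and $\psi$ for any other wall. We need the following result of Griffeth, in which the usual labels (an exponent vector and a standard tableau) are replaced by alcoves.

\begin{proposition}[{\cite[section 5]{Gr}}]\label{p:griffeth}
Over $\Frac\widehat R$, the module $\widehat M(\lambda)$ has a basis of $\Cp$-eigenvectors $f_Y$ with distinct eigenvalues, indexed by the alcoves $Y\subseteq\Cc_\lambda$. The vector $f_Y$ has the weight of $Y$, and the dot of $b$ acts on it by $\eps_{\beta(b)}+rt\lfloor Y(b)/r\rfloor$. The intertwiner from $Y$ to an adjacent alcove $Y'$ sends $f_Y$ to a nonzero multiple of $f_{Y'}$ if $Y'\subseteq\Cc_\lambda$, and to zero otherwise.
\end{proposition}

Call a gallery in $\Cc_\lambda$ from the initial alcove to $Y$ \emph{direct} if it crosses no essential wall twice. The product of the intertwiners along a direct gallery depends only on $Y$. We normalise $f_Y$ to be the image of $f_\lambda$ under this product. Also choose a minimal gallery for each $Y$, and let $\psi_Y$ be the product of the operators $\psi$ along it.

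\begin{proposition}\label{p:standard}
\begin{enumerate}
\item The vectors $\psi_Yf_\lambda$ form an $\widehat R$-basis of $\widehat M(\lambda)$. If the gallery for $Y$ is replaced by another direct one, then $\psi_Yf_\lambda$ changes by a combination of vectors $\psi_{Y'}f_\lambda$, where fewer essential walls separate $Y'$ from $Y_\lambda$.
\item The modules $M(\lambda)$ and $L(\lambda)$ are graded by colour degree and by $\bv$-degree, with $f_\lambda$ in degree zero. The graded dimension of $1_{\nu_\mu}M(\lambda)$ is $K_{\lambda,\mu}(\bq,\bv)$.
\item The module $\widehat M(\lambda)$ has a symmetric $\star$-contravariant form with $(f_\lambda,f_\lambda)=1$. It induces a nondegenerate form on $L(\lambda)$. The graded dimension of each $1_\nu L(\lambda)$ is invariant under $\bv\mapsto\bv^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A minimal gallery to $Y$ never lowers a strand past an integer. The corresponding word $T_Y$ in the $s_i$ and $\Phi$ is therefore a monomial $x^m$ times a permutation. Let $T$ be the initial tableau. For fixed $m$, the permutations that occur are $w_mw$, where $w_m$ is the shortest permutation sorting $m$ and $wT$ runs over the standard tableaux. The vectors $wf_\lambda$ are triangular with respect to Young's basis, so they form a basis of $\lambda$. Hence the $T_Yf_\lambda$ form an $\widehat R$-basis.

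Both $T_Yf_\lambda$ and $\psi_Yf_\lambda$ are nonzero multiples of $f_Y$, plus terms indexed by alcoves nearer to the initial one. By the proof of Lemma \ref{l:KLR}, the two leading coefficients differ by a unit of $\widehat R$. So the $\psi_Yf_\lambda$ form a basis too. For any direct gallery, the leading coefficient is the product of the inverse linear forms of the walls of type (i) crossed, which depends only on $Y$. Every other term omits at least one crossing of type (i). This proves the second assertion.

(2) Give $f_Y$ the degrees of the product of intertwiners that defines it. The generators of $\Ca$ act on this basis with homogeneous coefficients, and $\psi_Yf_\lambda$ is homogeneous of Euler degree $|Y|$ and $\bv$-degree $\deg Y$. By (1), the structure constants in the basis $\psi_Yf_\lambda$ are homogeneous polynomials. Setting $t=\eps=0$, we get the gradings on $M(\lambda)$. The unique maximal Euler-graded submodule is stable under them.

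(3) Declare the $f_Y$ to be orthogonal. Let $(f_Y,f_Y)$ be the product, over the essential walls $H$ separating $Y$ from $Y_\lambda$, of $-1$ for type (i) and of $\ell_H|_{\xi_b=\eps_{\beta(b)}}$ for types (ii) and (iii). This form is contravariant by the definition of $\star$. It takes values in $\widehat R$, because $(af_\lambda,a'f_\lambda)=(f_\lambda,a^\star a'f_\lambda)$. On $M(\lambda)$ its radical is the maximal graded submodule. On $L(\lambda)$ it pairs $\bv$-degree $d$ with $\bv$-degree $-d$, within each weight space and Euler degree.
\end{proof}

\section{Central elements and their brackets}\label{s:central}

\subsection{Rim hooks}
Fix $\lambda\in\Cf$ and an interval $I$ of colours. Let $n^j_a$ be the number of boxes of colour $a$ in $\lambda^j$. The number of removable boxes of $\lambda^j$ with colour in $I$, minus the number of addable ones, is
\begin{equation}\label{e:mI}
m_I^j=\sum_{a\in I}\big(2n^j_a-n^j_{a-1}-n^j_{a+1}-\delta(a=h_j)\big).
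\end{equation}
It equals $1$ if $\lambda^j$ has a removable rim hook with set of colours $I$, it equals $-1$ if $\lambda^j$ has an addable one, and it is $0$ otherwise. Let $\sR_I$ and $\sA_I$ be the sets of $j$ in the first and second cases, and let $k_I$, $l_I$ be their sizes. Then $m_I=k_I-l_I$. Also $\sum_Ik_I=n$, since removable rim hooks correspond to boxes. We consider only intervals with $k_I>0$.

\subsection{The central elements}
Order the colours totally, so that $a<a+1$. Let $\nu^\circ$ be the weight with weakly increasing colours and all residues equal to $r-1$. The algebra $1_{\nu^\circ}\Ca1_{\nu^\circ}$ contains the permutations of strands of equal colour. Let $e^\circ$ be their average.

A \emph{transversal} $J$ consists of one strand of each colour in $I$. Write $\xi_J$ for the dot of its strand of lowest colour, and $\tau_J\in\widehat S_n$ for the translation that raises its strands by $r$. Let $\gamma_J$ be the product of the differences between the dot of $b$ and the dot of $b'$, over all $b\in J$ and $b'\neq b$ of the same colour. If $J$ is raised by $r$, each of its strands meets the strands outside $J$ of adjacent colours once, and it passes each residue once. Let $\ell_J$ be the product of the forms $\ell_H$ of the walls of types (ii) and (iii) so crossed. We have $\ell_J=\ell_J^+\ell_J^-$, where $\ell^+_J$ collects the linear factors of the operators $\psi$ on the way up, and $\ell_J^-$ those on the way down.

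Start from an alcove of weight $\nu^\circ$, and let $J$ consist of the last strand of each colour in $I$. Raise these strands by a little less than $r$, keeping their order, until each is the first of its colour. No wall of type (i) is crossed. Let $U$ be the resulting product of operators $\psi$. Let $\partial$ be the product of the divided differences that carry each of these strands across the others of its colour. On polynomials symmetric in the remaining strands, $\partial$ acts, up to sign, by dividing by $\gamma_J$ and summing over all transversals. So
\[
A^+_i=\partial\,U\,\xi_J^i\,e^\circ\in e^\circ\Ca e^\circ\qquad(i\geq0).
\]
Define $A_i^-$ in the same way, by lowering the first strands. Modulo $t$, and after adjusting an overall sign, we have $A_i^\pm=z^\pm_{I,i}\,e^\circ$, where
\begin{equation}\label{e:z}
z^\pm_{I,i}=\sum_\nu\sum_J\frac{\xi_J^i\,\ell_J^\pm}{\gamma_J}\,\tau_J^{\pm1}\,1_\nu .
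\end{equation}

\begin{lemma}\label{l:z}
The elements $z^\pm_{I,i}$ lie in the centre of $\widehat\Ca/(t)$. They have colour degree $\pm r\sum_{a\in I}[a]$ and $\bv$-degree $2-m_I+2i$. Moreover $(z^+_{I,i})^\star=\pm z^-_{I,i}$, with a sign independent of $i$.
\end{lemma}

\begin{proof}
The algebra $\widehat\Ca/(t)$ is obtained from $\sH_R/(t)$ by completing the central subalgebra $\bbc[\eps][u]^{S_n}$, and $\Frac(\widehat\Cp/(t))\rtimes\widehat S_n$ is a central localisation of it. At $t=0$ the translations $\tau_J$ commute with the polynomials, and \eqref{e:z} is symmetric in strands of equal colour. So $z^\pm_{I,i}$ is central in the localisation. The corner cut out by $e^\circ$ is commutative, so $e^\circ$ has reduced trace $1$, and $z^\pm_{I,i}$ is the reduced trace of $A^\pm_i$. As $Z$ is normal, the reduced trace maps $\sH_R/(t)$ into $Z$. Hence it maps $\widehat\Ca/(t)$ into its centre.

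Let $n_a=\sum_jn^j_a$. The operator $U$ crosses $\sum_{a\in I}(n_{a-1}+n_{a+1}+\#\{j:h_j=a\})-2(|I|-1)$ essential walls, and $\partial$ has degree $-2\sum_{a\in I}(n_a-1)$. By \eqref{e:mI}, the total degree is $2-m_I$. Finally, modulo $t$ we have $\tau_J^\star=\pm(\ell_J^-/\ell_J^+)\tau_J^{-1}$, with a sign independent of $J$.
\end{proof}

\subsection{A formula for the brackets}
Let $\fp$ be the central character of $L(\lambda)$. We regard the $z^\pm_{I,i}$ as elements of $\widehat Z$. Central elements of Euler degree zero act on $\widehat M(\lambda)/(t)$ by scalars, and those of negative degree act by zero. Sending the former to these scalars, and all elements of nonzero degree to $0$, defines a homomorphism
\[
\chi:\widehat Z\to\bbc[[\eps]].
\]
It vanishes in every nonzero colour degree. By Proposition \ref{p:standard}(3), $\chi(z^\star)=\chi(z)$.

\begin{proposition}\label{p:bracket}
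There is a constant $C_I\neq0$ such that, for all $i,i'\geq0$,
\[
\chi\big(\{z^-_{I,i'},z^+_{I,i}\}\big)=C_I\sum_{j\in\sR_I}c_j\,\eps_j^{i+i'},\qquad
c_j=\frac{\prod_{j'\in\sA_I}(\eps_j-\eps_{j'})}{\prod_{j'\in\sR_I\setminus\{j\}}(\eps_j-\eps_{j'})}.
\]
At $\eps=0$ this equals $C_I$ if $i+i'=m_I-1$, and it vanishes otherwise.
\end{proposition}

\begin{proof}
Over $\Frac\widehat R$, the space $e^\circ\widehat M(\lambda)$ has one eigenvector for each system of integer parts $\lfloor Y(b)\rfloor$ realised by an alcove of $\Cc_\lambda$ of weight $\nu^\circ$. There is a least such system, in which the boxes in row $k$ have $\lfloor Y(b)/r\rfloor=k-1$. Let $f^\circ$ be its eigenvector. It is killed by $A^-_{i'}$. The commutator of $A^-_{i'}$ and $A_i^+$ computes the Poisson bracket. So the left hand side is the value at $t=0$ of $t^{-1}$ times the eigenvalue of $A^-_{i'}A^+_i$ on $f^\circ$.

Raising a transversal $J$ from the least system keeps us in $\Cc_\lambda$ exactly when $\lambda\setminus J$ is an $r$-partition. By Proposition \ref{p:griffeth}, the other transversals contribute zero, and only the transversal that was raised can be lowered again. The eigenvalue is therefore
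\begin{equation}\label{e:sum}
\sum_J\pm\,\xi_J^i(\xi_J+rt)^{i'}\frac{\ell_J}{\gamma_J\gamma_J'},
\end{equation}
summed over these $J$ and evaluated at the dots of $f^\circ$. Here $\gamma'_J$ is the value of $\gamma_J$ after raising. All the linear factors in the fraction are nonzero, as they belong to walls between two alcoves of $\Cc_\lambda$.

Such a $J$ is a disjoint union of removable rim hooks, and the colours of two of them in the same component are not adjacent. Consider one of these hooks, in $\lambda^j$, with set of colours $I'$. A factor that involves one of its boxes, together with another box of $\lambda^j$ or a wall $Y(b)\in j+r\bbz$, is a nonzero constant times $t$. The count in the proof of Lemma \ref{l:z}, applied to $\lambda^j$ alone, shows that these factors have total degree $2-m^j_{I'}=1$. Every other factor is congruent to some $\pm(\eps_j-\eps_{j'})$, $j'\neq j$, modulo $t$. So the term of $J$ vanishes at $t=0$ to order equal to the number of its rim hooks.

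To first order, only the single rim hooks contribute, one for each $j\in\sR_I$. For these, \eqref{e:mI} shows that $\eps_j-\eps_{j'}$ occurs with exponent $-m_I^{j'}$. Hence the left hand side equals $\sum_{j\in\sR_I}C_{I,j}\,c_j\,\eps_j^{i+i'}$ for some nonzero constants $C_{I,j}$. It lies in $\bbc[[\eps]]$, so it has no pole along $\eps_j=\eps_{j'}$. This forces $C_{I,j}=C_{I,j'}$.

Finally, $\sum_jc_j\eps_j^{i+i'}$ is the sum of the residues of $x^{i+i'}\prod_{\sA_I}(x-\eps_{j})/\prod_{\sR_I}(x-\eps_{j})$. At $\eps=0$ this function is $x^{i+i'-m_I}$.
\end{proof}

\section{Composition numbers}\label{s:composition}

We keep $\lambda$, $\fp$ and $\chi$. The simple modules killed by $\fp$ are the $L(\mu)$ for $\mu$ in a subset of $\Cf$.

\subsection{Compatible gradings}
Let $\Gamma$ be the group generated by $\star$ and by the compact torus that defines the colour degree and the $\bv$-degree. By Lemma \ref{l:KLR}, $\sH_\fp$ is also the completion of $\Ca$ at the annihilator of these $L(\mu)$. By Proposition \ref{p:standard}, $\Gamma$ acts on it by automorphisms and anti-automorphisms.

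The orthogonal projections onto the lines $\bbc f_\mu\subseteq L(\mu)$ are $\Gamma$-invariant. Take a combination of them with distinct nonzero coefficients, and lift it to an invariant element of $\sH_\fp$ by averaging. Its spectral idempotents are invariant lifts $e_\mu$ of the projections. We use them to define $\Lambda$, on which $\Gamma$ then acts.

Let $\fd$ be the derivation of $\Lambda$ that acts by $k$ on $\Lambda_k$ for some radical grading. It kills $\bbk$, multiplies $t$ and $\eps$ by $2$, and acts by $k$ on the $k$-th quotient of the $\Gamma$-stable filtration \eqref{e:filtration}. Its average over $\Gamma$ has the same properties, so the eigenspaces of the average form another radical grading. We may therefore assume that the radical grading is $\Gamma$-invariant. Let $\eta$ be the derivation
\[
\eta=(\bv\text{-degree})-(\text{radical degree}).
\]
It is semisimple on each $\Lambda_k$, commutes with $\Gamma$, and kills $\bbk$, $t$ and $\eps$. In particular, it is a derivation of the Poisson bracket on $\widehat Z$.

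\subsection{A tensor decomposition}
Let $N_I^\pm$ be the span of the components of radical degree one of the elements $z^\pm_{I,i}$, $0\leq i<m_I$. These components lie in $\widehat Z$. Put $N^\pm=\bigoplus_IN_I^\pm$ and $N=N^+\oplus N^-$. The space $N$ is stable under $\Gamma$.

\begin{lemma}\label{l:split}
We have $\dim N_I^\pm=\max(m_I,0)$, and
\[
\Lambda/(t)=\bbc[[N]]\,\widehat\otimes\,\Lambda',\qquad\widehat Z=\bbc[[N]]\,\widehat\otimes\,Z'.
\]
Here $\Lambda'$ is a subalgebra containing $\bbk$ and $\eps$, stable under $\Gamma$ and $\fd$, and its centre $Z'$ satisfies $\{N,Z'\}=0$.
\end{lemma}

\begin{proof}
The Poisson bracket has radical degree $-2$. So the constant term of a bracket depends only on the components of radical degree one. By the last assertion of Proposition \ref{p:bracket}, the chosen components are linearly independent, and the bracket restricts to a symplectic form on $N$.

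Since $t\in\Lambda_2$, we may regard $N$ as a subspace of $\Lambda_1$. Then $[z,z']=t\{z,z'\}$ is central in $\Lambda$ for $z,z'\in N$. Hence the derivations $t^{-1}\ad z$ of $\Lambda/(t)$ commute with each other. They lower the radical degree by one, and they act on $\bbc[N]$ as a complete set of partial derivatives. Let $\Lambda'$ be their common kernel. Taylor's formula gives the decomposition.
\end{proof}

\subsection{Comparison of the two gradings}

\begin{theorem}\label{t:compare}
On $\Lambda'$, the $\bv$-degree and the radical degree coincide.
\end{theorem}

\begin{proof}
Let $\eta'=1\otimes\eta$, a derivation of $\Lambda/(t)$ which commutes with $\Gamma$ and $\fd$. We must show that $\eta'=0$.

Let $\fq=\ker\chi$. The quotient of $\widehat Z$ by the elements of nonzero Euler degree is finite over $\bbc[[\eps]]$, so $\fq$ is a minimal prime over the ideal that they generate. The derivations $\eta$ and $\eta'$ preserve this ideal, hence also its minimal primes. So they preserve $\fq$, and $\chi\circ\eta=0$.

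Let $F=\Frac\bbc[[\eps]]$ and $T=(\fq/\fq^2)\otimes F$. For generic parameters, the Calogero--Moser space of $G(r,1,n)$ is smooth of dimension $2n$ \cite[Corollary 1.14]{EG}. Hence $\widehat Z_\fq$ is regular and $\dim_FT=2n$. Consider the symmetric bilinear form
\[
\langle z,z'\rangle=\chi(\{z^\star,z'\})
\]
on $T$. Distinct colour degrees are orthogonal for it, and $\eta$ is skew-adjoint. By Proposition \ref{p:bracket} and Vandermonde's determinant, the $z^+_{I,i}$ with $0\leq i<k_I$ span a subspace $T_I$ of dimension $k_I$, on which the form is equivalent to the diagonal form with entries $c_j$, $j\in\sR_I$. Since $\sum k_I=n$, we conclude that $T=\bigoplus_I(T_I\oplus T_I^\star)$. This is the decomposition by colour degree.

By Lemma \ref{l:split}, we have an orthogonal decomposition
\[
T_I=(N_I^+\otimes F)\oplus T_I',\qquad\dim T_I'=k_I-\max(m_I,0)=\min(k_I,l_I),
\]
where $T'_I$ is spanned by elements of $Z'$. The form on $N_I^+$ has constant coefficients.

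We claim that $T_I'$ is anisotropic. Put $s=\min(k_I,l_I)$, and choose $s$ disjoint pairs $(j_a,j_a')\in\sR_I\times\sA_I$. The differences $\eps_{j_a}-\eps_{j_a'}$ are regular parameters at the prime that they generate. They define a lexicographic valuation $F^\times\to\bbz^s$, for which all other differences of two variables are units. The valuation of $c_{j_a}$ is the $a$-th basis vector, and the other $c_j$ have valuation zero. For each class in $(\bbz/2)^s$, the parity of the number of entries of a diagonal form with valuation in that class is an invariant of the form. This follows from the residue homomorphisms of Springer \cite[Chapter VI, \S1]{La}, applied $s$ times. The constant form contributes only to the zero class. So the $s$ entries of a diagonalisation of $T_I'$ have valuations in $s$ distinct classes modulo $2$. No cancellation is possible in such a form, and the claim follows.

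An eigenvector of a skew-adjoint operator with nonzero eigenvalue is isotropic. As $\eta$ is diagonalisable, it vanishes on $T'_I$. So $\eta'$ vanishes on each $T_I$, and hence on $T$. It then vanishes on every $\fq^k\widehat Z_\fq/\fq^{k+1}\widehat Z_\fq=\Sym^kT$. Since $\widehat Z$ is a noetherian domain, each eigenvector of $\eta'$ in $\widehat Z$ has nonzero image in one of these spaces. Therefore $\eta'$ vanishes on $\widehat Z$.

By Lemma \ref{l:block}, $\eta'=\ad x$ for some $x\in\Lambda/(t)$. As $\eta'$ preserves the radical degree, we may take $x\in\bbk$. Then $x^\star=x$, so $\ad x$ anticommutes with $\star$. But $\eta'$ commutes with $\star$. Hence $\eta'=0$.
\end{proof}

\subsection{Character formulae}

\begin{proposition}\label{p:quotient}
The elements $z^+_{I,i}$, $0\leq i<m_I$, form a regular sequence on $M(\lambda)$. In the quotient $M'(\lambda)$, every composition factor other than the top has positive shift in $\bv$-degree.
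\end{proposition}

\begin{proof}
Put $\bar\Lambda=\Lambda/(t,\eps)$ and $\bar\Lambda'=\Lambda'/(\eps)$. We work one Euler degree at a time and omit completions. The graded dimension of $e_\mu M(\lambda)$ counts the composition factors $L(\mu)$, with their shifts.

A finite-dimensional graded module with simple top $L(\lambda)$ is a quotient of $M(\lambda)$ if and only if its other composition factors have positive Euler shift. Each graded piece of $M(\lambda)$ embeds in such a quotient. Therefore the map $x\mapsto xf_\lambda$ induces an isomorphism
\[
\bar\Lambda e_\lambda/\bar\Lambda\,(\rad\bar\Lambda\,e_\lambda)_{\leq0}\ \cong\ \mathsf eM(\lambda),
\]
where the subscript refers to the Euler degree. The spaces $N^+$ and $N^-$ have positive and negative Euler degree, respectively. By Lemma \ref{l:split}, the submodule in this formula is generated by $N^-e_\lambda$ and $(\rad\bar\Lambda'e_\lambda)_{\leq0}$. Hence
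\begin{equation}\label{e:tensor}
\mathsf eM(\lambda)\cong\bbc[N^+]\otimes\Delta',\qquad\Delta'=\bar\Lambda'e_\lambda/\bar\Lambda'(\rad\bar\Lambda'e_\lambda)_{\leq0}.
\end{equation}
By Theorem \ref{t:compare}, $\Delta'$ is the sum of $\bbc e_\lambda$ and of spaces of positive $\bv$-degree.

The $z^+_{I,i}$ agree with a basis of $N^+$ up to terms of higher radical degree. Each Euler degree of \eqref{e:tensor} is finite dimensional. So $\mathsf eM(\lambda)$ is also free over the polynomial ring in the $z^+_{I,i}$, with $\Delta'$ as a space of generators.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
Let $P'_{\lambda,\mu}(\bq,\bv)$ be the bigraded multiplicity of $L(\mu)$ in $M'(\lambda)$, and let $Q'_{\mu,\mu'}(\bq,\bv)$ be the bigraded dimension of $1_{\nu_{\mu'}}L(\mu)$. By Proposition \ref{p:quotient} and Lemma \ref{l:z}, the bigraded multiplicity of $L(\mu)$ in $M(\lambda)$ is $SP'_{\lambda,\mu}$, and $P'\equiv\textup{Id}$ modulo $\bq\bv\,\bbz[\bv][[\bq]]$. By Proposition \ref{p:standard}, $K=SP'Q'$, and $Q'$ is invariant under $\bv\mapsto\bv^{-1}$. The factorisation \eqref{e:factor} is unique, so $P'=P$. Set $\bv=1$ and apply \eqref{e:index}.
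\end{proof}

The algebra $\bar\Lambda$ is generated in radical degrees $0$ and $1$, and the module \eqref{e:tensor} is cyclic. This gives:

\begin{corollary}\label{c:layers}
The coefficients of $P$ are nonnegative. The graded multiplicity of $L(\mu)$ in the $k$-th radical layer of the graded module $M(\lambda)$ is the coefficient of $\bv^k$ in
\[
P_{\lambda,\mu}(\bq,\bv)\prod_{I:\,m_I>0}(1-\bq^{r|I|}\bv)^{-m_I}.
\]
\end{corollary}

\subsection{The groups $G(r,p,n)$}\label{ss:grpn}
Let $G'$ and $\theta$ be as in section \ref{ss:statement}, and put $t=\eps=0$. Adding the shift $\theta$ to all residues, while fixing the $x_i$, $y_i$ and $s_i$, defines an automorphism of $\sH_{0,c}$, by \eqref{e:relations}. The Cherednik algebra of $G'$ is the subalgebra fixed by all $p$ shifts.

If $\theta$ fixes $\lambda$, it acts on Young's basis by shifting the components of a tableau. This extends to compatible actions on $M(\lambda)=\bbc[\fh]\otimes\lambda$ and on $L(\lambda)$. By Clifford theory, the eigenspaces of the stabiliser of $\lambda$ on $\lambda$ are the irreducible $G'$-modules, and $L(\lambda)$ is semisimple over the Cherednik algebra of $G'$. Each eigenspace of $L(\lambda)$ is generated by its irreducible part of degree zero, so it is the corresponding simple module.

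\begin{proof}[Proof of Theorem \ref{t:B}]
Let $\mu$ be fixed by $\theta$. For a module $M$ with a compatible action of $\theta$, define an operator $\Theta$ on $1_{\nu_\mu}M$. It is $\theta$ followed by the permutation that restores the weight $\nu_\mu$ and exchanges only strands of different residues. We have $\Theta^e=1$.

The shift permutes the operators $\psi$. It takes $f_\lambda$ to a vector obtained from $f_\lambda$ by inessential crossings. So it takes the vector of a direct gallery to the vector of a direct gallery. Filter $1_{\nu_\mu}M(\lambda)$ by the number of essential walls crossed. By Proposition \ref{p:standard}(1), $\Theta$ permutes the basis $\psi_Yf_\lambda$ of the associated graded space. It fixes the fillings for which $Y(b)-\beta(b)$ is constant on each $\theta$-orbit of boxes.

Restriction to the first $r/e$ components identifies these fillings with the fillings $Y^\flat$ of $\lambda^\flat$ of type $\mu^\flat$, taken modulo $r/e$. Each essential wall crossed by $Y^\flat$ corresponds to $e$ walls of the same type crossed by $Y$, and two boxes in one orbit cross no wall between them. So $|Y|=e|Y^\flat|$ and $\deg Y=e\deg Y^\flat$. The bigraded trace of $\Theta$ on $1_{\nu_\mu}M(\lambda)$ is therefore $K^\flat_{\lambda^\flat,\mu^\flat}(\bq^e,\bv^e)$.

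By \eqref{e:z}, the shift fixes each $z^+_{I,i}$. Composition factors whose labels are not fixed by $\theta$ do not contribute to traces. So Proposition \ref{p:quotient} gives
\[
K^\flat(\bq^e,\bv^e)=S(\bq,\bv)\,P^\theta\,Q^\theta,
\]
where $P^\theta$ records the traces of $\theta$ on the multiplicity spaces of the modules $M'(\lambda)$, and $Q^\theta$ records the traces of $\Theta$ on the weight spaces of the simple modules. The entries of $P^\theta-\textup{Id}$ lie in $\bq\bv\,\bbc[\bv][[\bq]]$. The shift commutes with $\star$, so $\Theta$ preserves the contravariant forms. As $\Theta$ has finite order, $Q^\theta$ is invariant under $\bv\mapsto\bv^{-1}$ combined with complex conjugation. A factorisation with these properties is unique.

On the other hand, $K^\flat=S^\flat P^\flat Q^\flat$. For $m>0$, the exponents $2-m,4-m,\dots,m$ form a symmetric set together with the single exponent $m$. Since $m_I=em_I^\flat$, the ratio $S^\flat(\bq^e,\bv^e)/S(\bq,\bv)$ is invariant under $\bv\mapsto\bv^{-1}$. By uniqueness, $P^\theta=P^\flat(\bq^e,\bv^e)$. Thus
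\[
\ch(M(\lambda),g\theta,\bq)=S(\bq,1)\sum_\mu P^\flat_{\lambda^\flat,\mu^\flat}(\bq^e,1)\ch(L(\mu),g\theta,\bq),
\]
and the theorem follows by inverting the matrix.
\end{proof}

\begin{remark}\label{r:kappa}
If $\kappa=0$, then $\sH_{0,c}$ is the wreath product of the algebra for $n=1$ with $S_n$. By \eqref{e:relations}, the simple module for $n=1$ with lowest residue $j$ has dimension $d_j=\min\{d>0:h_{j+d}=h_j\}$. By Clifford theory, $L(\lambda)$ has a basis consisting of the vectors $x^m\otimes f$, where $f$ is a Young basis vector with residues $(\rho_i)$ and $0\leq m_i<d_{\rho_i}$. The shifts permute this basis, so this also settles the case of $G(r,p,n)$.
\end{remark}

\begin{remark}
We expect the $P_{\lambda,\mu}$ to be specialisations of parabolic versions of Lusztig's periodic polynomials \cite{Lu}, since $t=0$ is the critical level in the correspondence of \cite{RSVV}. This is neither proved nor used here.
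\end{remark}

\subsection{An example: the cuspidal block of $W(B_2)$}
Let $r=n=2$ and $(h_0,h_1)=(0,-1)$, which corresponds to a constant parameter $c$. For the colours $\{0,-1\}$, we have $\Cf=\{11\times0,\,0\times2,\,1\times1\}$ and $S=1$. Write $Y_0,Y_{-1}$ for the positions of the two boxes. The essential walls are $Y_0\in2\bbz$, $Y_{-1}\in1+2\bbz$ and $Y_0-Y_{-1}\in2\bbz$, all of degree one. For instance, the fillings of $1\times1$ of type $1\times1$ are obtained by adding $(2i,2j)$, $i,j\geq0$, to the initial one, and they have degree $i+j+|i-j|$. We find
\[
K=\frac1{(1-\bq^2\bv^2)(1-\bq^4\bv^2)}
\begin{pmatrix}1&\bq^4\bv^2&\bq\bv\\ \bq^4\bv^2&1&\bq\bv\\ (\bq+\bq^3)\bv&(\bq+\bq^3)\bv&1+\bq^2\bv^2\end{pmatrix}.
\]
Thus $P=K$ and $Q=\textup{Id}$. Theorem \ref{t:A} recovers the matrix $[n_{\lambda,\mu}(\bq)]$ found in \cite[section 3]{CDM}.

\subsection{Two examples with $S\neq1$}\label{ss:example2}
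Let $n=2$ and all $h_j=0$, and take the colours $\{0,0\}$.

If $r=2$, then $\Cf=\{1\times1\}$ and $m_{\{0\}}=2$. Summing over the fillings gives
\[
K=\frac{1+\bq^2}{(1-\bq^2)(1-\bq^2\bv^2)},\qquad S=\frac1{(1-\bq^2)(1-\bq^2\bv^2)},\qquad P=1,\qquad Q=1+\bq^2.
\]
The Dirac index polynomial is $(1-\bq^2)^2$, and $\dim L(1\times1)=8$. The central element $z^+_{\{0\},0}$ has $\bv$-degree zero, so the combinatorial grading is not positive. Without $S$, the recursion would return $1-\bq^2$, which is not the index of a finite-dimensional module.

If $r=3$, then $\Cf$ has three elements and $m_{\{0\}}=1$. For a cyclic permutation matrix $\Pi$ of order three, we get
\[
K=\frac{(1-\bq\bv\Pi)^{-1}(1+\bq^2\Pi^2)}{1-\bq^3\bv},\qquad S=\frac1{1-\bq^3\bv},\qquad P=(1-\bq\bv\Pi)^{-1}.
\]
The matrix of Dirac index polynomials is $(1-\bq^3)(1-\bq\Pi)$, and the three simple modules have dimension $6$.

\end{document}
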